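\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Sub}{\mathcal S}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gm}{\mathfrak m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
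\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Instantons of large charge and the $J$-equation]
{Noncommutative Instantons of Large Charge and Donaldson's $J$-equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A noncommutative $U(1)$ instanton on $\C^n$ is an inner product on an ideal of
finite codimension in $\C[z_1,\dots,z_n]$ which solves Nekrasov's equation
$$\sum_{i=1}^n[Z_i^\dagger,Z_i]=n\hbar\cdot\id .$$
We prove that instantons of charge of order $\hbar^{-n}$ produce curved K\"ahler
geometry. For every such ideal $\ga$ and every $n\ge2$, the instantons of $\ga^k$
with $\hbar=1/k$ converge, with an explicit rate, to a K\"ahler metric which has
the singularities of $\ga$ and solves Donaldson's $J$-equation. For $n=2$ this
gives Ricci-flat metrics, among them gravitational instantons of all types $A$,
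$D$, $E$. We extend the convergence to all graded families of ideals. We also
determine the semiclassical limits of arbitrary sequences of instantons: their
potentials are exactly the subsolutions of the $J$-equation lying below the flat
potential.
\end{abstract}

\maketitle

\section{Introduction}

Bhattacharya and Kontsevich \cite{BK} discuss Nekrasov's description of
noncommutative instantons by an infinite-dimensional King's equation. They ask
whether it is solvable, and what becomes of the solutions as $\hbar\to0$. For a
fixed sheaf the expected limit is a gauge field on flat space. Physicists have
long expected more: instantons of rank one should change the geometry of the
space itself, and in dimension four they should produce solutions of Einstein's
equations.

We prove this in the regime where the charge grows like $\hbar^{-n}$. The limit is
governed by another moment map equation, the $J$-equation. The proof uses no
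expansion in $\hbar$. Both equations obey a maximum principle, and for every
$\hbar$ a subsolution of either one gives an exact subsolution of the other.

\section{Motivations and background}

Throughout, $n\ge2$ and $\Pol=\C[z_1,\dots,z_n]$. All ideals have finite
codimension. For an ideal $\ga$ with generators $g_j$ we put
$|\ga|^2=\sum|g_j|^2$, and $V(\ga)$ is its finite set of zeros. The symbol $O(1)$
denotes a locally bounded function, and $u''=(\partial_i\bar\partial_ju)$ is the
complex Hessian. Hermitian forms are linear in the first argument, and
$h(f)=h(f,f)$.

\subsection{Three moment map equations}

\subsubsection{King's equation}
Let $(\mathcal V_v,T_a)$ be a finite-dimensional representation of a quiver, and
let $\eta_v$ be real numbers with $\sum\eta_v\dim\mathcal V_v=0$.

\begin{theorem}[King \cite{Ki}]\label{king}
If $\sum\eta_v\dim\mathcal V'_v<0$ for all subrepresentations
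$\mathcal V'\ne0,\mathcal V$, then there are inner products on the spaces
$\mathcal V_v$ for which $\sum_a[T_a^\dagger,T_a]$ acts on each $\mathcal V_v$ as
the scalar $\eta_v$.
\end{theorem}

\subsubsection{Nekrasov's equation}
Let $Z_i$ be multiplication by $z_i$ on an ideal $I\subset\Pol$. One looks for an
inner product on $I$ such that
\begin{equation}\label{nek}
\sum_{i=1}^n[Z_i^\dagger,Z_i]=n\hbar\cdot\id .
\end{equation}
This is the Hermitian Yang--Mills equation on noncommutative $\C^n$. The
curvature is $[Z_i^\dagger,Z_j]-\hbar\delta_{ij}$, up to a factor, and the charge
is $\dim\Pol/I$. For $n=2$ solutions come from the deformed ADHM construction
\cite{NS,Fu,Ne}. Rotationally symmetric solutions are known for all $n$
\cite{KS}. Unique solvability, under a suitable condition at infinity, is
Nekrasov's Conjecture~1 in \cite{BK}.

\subsubsection{Donaldson's $J$-equation}
Let $\chi=\ddb|z|^2$. A K\"ahler form $\omega=\ddb u$ solves the $J$-equation
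\cite{Do,Ch} if
\begin{equation}\label{J}
\chi\wedge\omega^{n-1}=\omega^n,\qquad\text{that is,}\qquad\tr\,(u'')^{-1}=n .
\end{equation}
For the compact theory see \cite{SoW,GC}. As observed in \cite{Ch}, for $n=2$
equation \eqref{J} says that $2\omega-\chi$ is a K\"ahler form with
$(2\omega-\chi)^2=\chi^2$. In particular $2\omega-\chi$ is Ricci-flat.

\subsection{Geometry from gauge fields}
Seiberg and Witten \cite{SW} proposed a change of variables which turns
noncommutative $U(1)$ instantons into commutative solutions of a nonlinear
equation; see also \cite{MMMS}. On $\C^2$ their equation is \eqref{J} in other
notation. Salizzoni, Torrielli and Yang \cite{STY} recognized the Eguchi--Hanson
metric in its radial solution. They noticed that the charge of this solution is
not quantized, and asked whether other ALE spaces arise from $U(1)$ instantons. A
general correspondence with gravitational instantons was proposed in \cite{YS}.
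Braden and Nekrasov \cite{BN} argued that the commutative description lives on a
blow-up of $\C^2$. The ``quantum foam'' of \cite{INOV} interprets ideals as
K\"ahler geometries on blow-ups of $\C^3$.

The passage from operators to metrics in these works rests on physical
arguments, such as the approximation of slowly varying fields. We know of no
earlier convergence theorem, nor of an identification of the limiting metric for
a general ideal.

\subsection{Related methods}
Dervan and Keller \cite{DK} approximate solutions of the $J$-equation on
projective manifolds by $J$-balanced metrics. These solve a finite-dimensional
integral equation, different from \eqref{nek}. The closest work in technique is
that of Liu \cite{Li}; see also \cite{FLZZ}. Liu shows, using H\"ormander's
estimate, that Demailly's Bergman regularization preserves bounds on
$\tr\,(u'')^{-1}$. Propositions \ref{deq} and \ref{quant} below factor this
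inequality through the operator $\sum[Z_i^\dagger,Z_i]$. The use of a maximum
principle to compare quantum and classical solutions goes back to Berndtsson's
work on geodesics \cite{Be}. Theorem \ref{all} is an analogue of Poletsky's
approximation by multipole Green functions \cite{Po}.

\section{Results: synopsis}

Let $F$ be the Fock space of entire functions, with norm
$$\|f\|^2=(\pi\hbar)^{-n}\int|f|^2e^{-|z|^2/\hbar}.$$
Let $F_I\subset F$ consist of the functions whose germs lie in $I$ at every
point. It is the closure of $I$. Consider the closed operators
$$\gamma:F_I\to F_I^n,\quad\gamma f=(z_if)_i,\qquad\qquad
\rho:F_I^n\to F_I,\quad\rho g=\sum_iz_ig_i,$$
on their maximal domains. Forms on $F_I$ are extended to $F_I^n$ by summation.

\begin{definition}
A \emph{metric} on $I$ is a form $h=\langle H\cdot,\cdot\rangle$ on $F_I$, where
$H$ is positive and invertible and $H-1$ is compact. Let
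$\rho^\dagger=(Z_i^\dagger)_i$ be the $h$-adjoint of $\rho$. The metric is an
\emph{instanton} if \eqref{nek} holds in the sense of closed forms:
$$\dom\gamma=\dom\rho^\dagger,\qquad
h(\gamma f)-h(\rho^\dagger f)=n\hbar\,h(f)\quad\text{on this domain}.$$
\end{definition}

As a preliminary step we need Conjecture~1 of \cite{BK} for ideals, and we
include a proof. Compactness of $H-1$ is our condition at infinity. We do not use
or assert the trace class condition tentatively suggested in \cite{BK}.

\begin{prop}\label{exist}
For every $\hbar>0$, every ideal $I$ carries a unique instanton.
\end{prop}

Let $K_x\in F_I$ be the reproducing kernel of the instanton, so that
$h(f,K_x)=f(x)$. It is a coherent state: $Z_i^\dagger K_x=\bar x_iK_x$. The
\emph{potential} of the instanton is
$$u_{I,\hbar}(x)=\hbar\log h(K_x).$$
Its Hessian is $\hbar$ times the Fubini--Study metric on the family of coherent
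states. For $x\notin V(I)$ let $e_x=K_x/h(K_x)^{1/2}$. The expectations of the
commutators $\hbar^{-1}[Z_i^\dagger,Z_j]$ in this state form the matrix
$$\Theta_{I,\hbar}(x)_{ij}=\hbar^{-1}\bigl(h(Z_je_x,Z_ie_x)
-h(Z_i^\dagger e_x,Z_j^\dagger e_x)\bigr).$$
Here is our main result.

\begin{theorem}\label{main}
Let $\ga$ be a proper ideal, $S=V(\ga)$, and $c>0$.
\begin{enumerate}
\item There is a unique strictly plurisubharmonic $C^2$ solution $u=U_{\ga,c}$ of
\eqref{J} on $\C^n\setminus S$ such that $u=c\log|\ga|^2+O(1)$ near $S$ and
$u-|z|^2\to0$ at infinity. It is real analytic.
\item Let $u_k$ and $\Theta_k$ belong to the instanton of $\ga^k$ with
$\hbar=c/k$, where $k\ge n$. Outside any neighbourhood of $S$, uniformly,
$$0\le u-u_k\le C/k .$$
\item For every compact set $\Omega\subset\C^n\setminus S$,
$$\int_\Omega\Bigl(|u_k''-u''|+|\Theta_k-(u'')^{-1}|\Bigr)\le C_\Omega/\sqrt k .$$
\end{enumerate}
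In particular, for $n=2$ the forms $\ddb(2u_k-|z|^2)$ converge to a Ricci-flat
K\"ahler form on $\C^2\setminus S$.
\end{theorem}

By (1), $\omega=\ddb u$ extends to the blow-up of $\ga$ as a positive current
with bounded local potentials, in agreement with \cite{BN,INOV}. The limit
$\Theta_k\to(u'')^{-1}$ is the Seiberg--Witten relation between noncommutative
and commutative curvature. The charge of $\ga^k$ is asymptotic to
$\hbar^{-n}c^ne(\ga)/n!$, where $e(\ga)$ is the Hilbert--Samuel multiplicity.

\begin{theorem}\label{graded}
Let $I_1,I_2,\dots$ be proper ideals with $I_kI_l\subset I_{k+l}$. Then
$u_{I_k,1/k}$ converges in $L^1_{\rm loc}(\C^n)$ to the upper semicontinuous
regularization $u$ of $\sup_kU_{I_k,1/k}$. Outside $V(I_1)$ the function $u$ is
locally bounded, and $\chi\wedge(\ddb u)^{n-1}=(\ddb u)^n$ in the sense of
Bedford and Taylor.
\end{theorem}

Without a hypothesis on the ideals, exactly one half of the equation survives.

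\begin{theorem}\label{all}
A plurisubharmonic function $v$ on $\C^n$ is an $L^1_{\rm loc}$ limit of
potentials $u_{I_\nu,\hbar_\nu}$ with $\hbar_\nu\to0$ if and only if $v\le|z|^2$
and $\tr\,(v'')^{-1}\le n$ in the weak sense of Definition \ref{defS}.
\end{theorem}

\section{Subsolutions in two settings}

\subsection{The commutative setting}
For a Hermitian matrix $A$ put
$$\Lambda(A)=n\min\{\tr(B^2A):\ B\ge0,\ \tr B=1\}.$$
This function is monotone, concave and homogeneous of degree one. For $A>0$ the
Cauchy--Schwarz inequality gives $\Lambda(A)=n/\tr A^{-1}$, with minimizer
$B=A^{-1}/\tr A^{-1}$. Taking $B$ of rank one, we see that $\Lambda(A)\ge1$
forces $A\ge1/n$. So \eqref{J} is the equation $\Lambda(u'')=1$.

\begin{definition}\label{defS}
For $\Omega\subset\C^n$ open, $\Sub(\Omega)$ is the set of locally integrable
plurisubharmonic functions $v$ such that $n\tr(B^2v'')\ge1$ as distributions, for
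every constant $B\ge0$ of trace one. We write $\Sub=\Sub(\C^n)$.
\end{definition}

It suffices to take $B>0$. Each condition then says that $v$ minus a quadratic
form is subharmonic in suitable linear coordinates. Hence membership in $\Sub$ is
local. It is preserved by maxima, regularized suprema of families locally bounded
above, $L^1_{\rm loc}$ limits, convex combinations, mollification, and addition
of plurisubharmonic functions. For $v\in\Sub$ the function $v-|z|^2/n$ is
plurisubharmonic and $v-|z|^2$ is subharmonic. Let $\Sub_0$ be the set of
$v\in\Sub$ with $v-|z|^2\to0$ at infinity. These satisfy $v\le|z|^2$.

We need some barriers. For $b>0$ define $y(t)\ge b$ by $t=y-b^ny^{1-n}$, and put
\begin{equation}\label{G}
G_b(z)=|z|^2-\int_{|z|^2}^\infty\frac{y(t)-t}{t}\,dt .
\end{equation}
The integral converges because $n\ge2$. At $t=|z|^2$ the eigenvalues of $G_b''$
are $y/t$, with multiplicity $n-1$, and $dy/dt$. So $G_b$ solves \eqref{J} off
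the origin, $G_b\in\Sub_0$, and $G_b=b\log|z|^2+O(1)$. For a finite set $S$ with
$s$ elements, the function
\begin{equation}\label{Psi}
\Psi_{S,b}(z)=|z|^2+\frac1s\sum_{p\in S}\bigl(G_{sb}(z-p)-|z-p|^2\bigr)
\end{equation}
lies in $\Sub_0$, is smooth off $S$, and equals $b\log|z-p|^2+O(1)$ near each
$p\in S$.

\subsection{The noncommutative setting}
Hermite interpolation gives a bounded projection $\sigma:F\to\Pol$ of finite rank
with kernel $F_I$. Applying $1-\sigma$ to Taylor polynomials shows that $I$ is a
core for $\gamma$ and that $I^{\oplus n}$ is a core for $\rho$.

For a bounded Hermitian form $a$ on $F_I$, and for $f\in\dom\gamma$,
$g\in\dom\rho$, put
$$\E_a(f,g)=a(\gamma f)-n\hbar\,a(f)-2\re a(f,\rho g)+a(g).$$
This is linear in $a$. For a metric $h$ and $f\in\dom\gamma\cap\dom\rho^\dagger$,
\begin{equation}\label{square}
\E_h(f,g)=h(\gamma f)-h(\rho^\dagger f)-n\hbar\,h(f)+h(g-\rho^\dagger f).
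\end{equation}

\begin{definition}
A bounded form $a\ge0$ on $F_I$ is a \emph{supersolution} if $\E_a\ge0$. A metric
$h$ is a \emph{subsolution} if $\dom\rho^\dagger\subset\dom\gamma$ and
$h(\gamma f)\le h(\rho^\dagger f)+n\hbar\,h(f)$ on $\dom\rho^\dagger$.
\end{definition}

The first condition can be checked on $I\times I^{\oplus n}$, and the second on
any core for $\rho^\dagger$. If a metric is a supersolution and
$f\in\dom\gamma$, then $g\mapsto h(f,\rho g)$ is bounded, so
$f\in\dom\rho^\dagger$. By \eqref{square}, a metric is an instanton exactly when
it is both a subsolution and a supersolution. The Fock form is a supersolution on
every ideal, since for it $\E(f,g)=\sum\|\hbar\partial_if-g_i\|^2$.

\begin{prop}[Comparison]\label{comp}
Let $J\subset I$ be ideals, $h$ a subsolution on $J$, and $a$ a supersolution on
$I$. If $t\ge0$ and the form $a-t\|\cdot\|^2$ is compact, then $a\le th$ on $F_J$.
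\end{prop}

\begin{proof}
We work in the Hilbert space $(F_J,h)$, where $a$ is represented by $t$ plus a
compact operator. Suppose that its norm $\lambda$ exceeds $t$. Then
$b=\lambda h-a\ge0$ has a nonzero finite-dimensional null space $E$.

The operator $R=\rho\rho^\dagger$ is self-adjoint and nonnegative. For
$f\in\dom R$ we have $\E_h(f,\rho^\dagger f)\le0\le\E_a(f,\rho^\dagger f)$. Hence
$\E_b(f,\rho^\dagger f)\le0$, and so
$$b(\gamma f)\le n\hbar\,b(f)+2\re b(f,Rf).$$
For any $f\in F_J$ put $f_s=e^{-s(R+n\hbar/2)}f$. For $s>0$ we obtain
$$\frac d{ds}\,b(f_s)\le-b(\gamma f_s).$$
If $f\in E$, it follows that $f_s\in E$ and $z_if_s\in E$. The map $f\mapsto f_1$
is an injective endomorphism of $E$, so it is onto. Thus $z_1E\subset E$. This is
impossible, because multiplication by $z_1$ has no eigenvectors.
\end{proof}

\subsection{From operators to potentials}

\begin{prop}\label{deq}
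For an instanton on $I$, with potential $u$ and matrix $\Theta$, we have
\begin{equation}\label{CR}
u''>0,\qquad\Theta\ge(u'')^{-1},\qquad\tr\Theta=n\qquad\text{outside }V(I).
\end{equation}
Moreover $u\in\Sub$, $u\le|z|^2$, and $u\le\hbar\log|I|^2+O(1)$.
\end{prop}

\begin{proof}
Since $e_x\in\dom\rho^\dagger$, the equation gives $\tr\Theta=n$. The matrix
inequality is of Cram\'er--Rao type. Put $v_i=(z_i-x_i)e_x$. These vectors are
orthogonal to $e_x$, and $h(v_j,v_i)=\hbar\Theta_{ij}$. Let $w_j$ be the
component of $h(K_x)^{-1/2}\,\partial K_x/\partial\bar x_j$ orthogonal to $e_x$.
The reproducing property gives
$$h(v_i,w_j)=\delta_{ij},\qquad h(w_j,w_i)=\partial_i\bar\partial_j\log h(K_x).$$
So $\left(\begin{smallmatrix}\hbar\Theta&1\\1&u''/\hbar\end{smallmatrix}\right)$
is a Gram matrix, and its positivity proves \eqref{CR}. As $u$ is
plurisubharmonic on $\C^n$, the inequalities defining $\Sub$ extend across the
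finite set $V(I)$.

Proposition \ref{comp} gives $\|\cdot\|^2\le h$, whence
$h(K_x)\le e^{|x|^2/\hbar}$. Finally, $|f|/|I|$ is bounded on any ball for each
$f\in F_I$. By the uniform boundedness principle, $h(K_x)\le C|I|^2(x)$ on that
ball.
\end{proof}

\subsection{From potentials to operators}
For a plurisubharmonic function $\psi$, let $\J(\psi)$ be the sheaf of germs $f$
with $|f|^2e^{-\psi}$ locally integrable. We use three classical results.
\begin{itemize}
\item[\bf(L1)] (H\"ormander; \cite[Ch.~VIII, \S6]{De}.) Let $\psi$ be smooth and
strictly plurisubharmonic near a closed ball. On the ball, for holomorphic
$f\in L^2$, the solution of $\bar\partial v=f\,d\bar z_i$ of least norm satisfies
$\int|v|^2e^{-\psi}\le\int((\psi'')^{-1})_{ii}\,|f|^2e^{-\psi}$.
\item[\bf(L2)] (Ohsawa--Takegoshi; \cite{Oh}.) If $\psi$ is plurisubharmonic on
$\C^n$ and $\psi(0)>-\infty$, there is an entire $f$ with $f(0)=1$ and
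$\int|f|^2e^{-\psi}(1+|z|^2)^{-n-1}\le C_ne^{-\psi(0)}$.
\item[\bf(L3)] (Nadel, Skoda; \cite[\S9.3.D and Theorem 9.6.21]{La}.) The sheaf
$\J(\psi)$ is coherent. If $\psi\le(j+n)\log|\ga|^2+(l+n)\log|\gb|^2+O(1)$ with
integers $j,l\ge0$, then $\J(\psi)\subset\ga^j\gb^l$.
\end{itemize}
For $\varphi\in\Sub_0$ the zero set of $\J(\varphi/\hbar)$ is compact and
analytic, hence finite. So we can regard $\J(\varphi/\hbar)$ as an ideal of
$\Pol$.

\begin{prop}\label{quant}
Let $\varphi\in\Sub_0$ and $J=\J(\varphi/\hbar)$. Then
$$h_\varphi(f)=(\pi\hbar)^{-n}\int|f|^2e^{-\varphi/\hbar}$$
is a metric on $J$ and a subsolution. Its reproducing kernel $K^\varphi$
satisfies $\hbar\log h_\varphi(K_x^\varphi)\ge\varphi(x)-C_n\hbar$, where $C_n$
depends only on $n$.
\end{prop}

\begin{proof}
An entire function has finite $h_\varphi$-norm exactly when it lies in $F_J$.
Since $h_\varphi\ge\|\cdot\|^2$ and both norms are complete, they are equivalent.
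Apply the closed graph theorem to the bounded sections of $J$ on the ball
$B_{r+1}$. It gives $\int_{B_r}|f|^2e^{-\varphi/\hbar}\le C_r\sup_{B_{r+1}}|f|^2$.
By Montel's theorem the ball $B_r$ therefore contributes a compact form to
$h_\varphi-\|\cdot\|^2$. The contribution of its complement tends to zero in norm
as $r\to\infty$. Thus $h_\varphi$ is a metric.

Take mollifications $\varphi_j\downarrow\varphi$. Let $h_j$ be the form defined
by integrating $e^{-\varphi_j/\hbar}$ over $B_j$, and let $K^j$ be its Bergman
kernel. In this Bergman space $Z_i$ is bounded, and $\bar z_if-Z_i^\dagger f$ is
the least solution of $\bar\partial v=f\,d\bar z_i$. Its squared norm is
$h_j(z_if)-h_j(Z_i^\dagger f)$. Since $\tr\,(\varphi_j'')^{-1}\le n$, summing
{\bf(L1)} over $i$ gives $\sum[Z_i^\dagger,Z_i]\le n\hbar$. For a finite sum
$f_j=\sum_xc_xK^j_x$ this reads
\begin{equation}\label{kern}
h_j(\gamma f_j)\le\sum_{x,y}c_x\bar c_y\Bigl(n\hbar+\sum_i\bar x_iy_i\Bigr)K^j_x(y).
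\end{equation}
The forms $h_j$ increase to $h_\varphi$, so $K_x^j\to K_x^\varphi$ locally
uniformly. Indeed, these functions form a normal family, and any limit $g$
satisfies $h_\varphi(g)\le g(x)$ and $g(x)\ge K_x^\varphi(x)$, so that
$h_\varphi(g-K_x^\varphi)\le0$. By Fatou's lemma, \eqref{kern} gives the
subsolution inequality on the span of the $K_x^\varphi$. This span is a core for
$\rho^\dagger$, because the adjoint of the restriction of $\rho^\dagger$ to it is
the maximal operator $\rho$.

For the last assertion, apply {\bf(L2)} in the variable
$\zeta=(z-x)/\sqrt\hbar$ to the plurisubharmonic function
$\varphi/\hbar-|\zeta|^2/n$. We obtain $f$ with $f(x)=1$ and
$h_\varphi(f)\le C_n'e^{-\varphi(x)/\hbar}$.
\end{proof}

\begin{corollary}\label{lower}
Let $u$ be the potential of an instanton on $I$. If $\varphi\in\Sub_0$ and
$\J(\varphi/\hbar)\subset I$, then $u\ge\varphi-C_n\hbar$.
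\end{corollary}

\begin{proof}
Proposition \ref{comp} gives $h\le h_\varphi$ on $F_J$, and
$h(K_x)=\sup_f|f(x)|^2/h(f)$.
\end{proof}

\section{Construction of the instanton}

Here we prove Proposition \ref{exist}. Uniqueness follows from Proposition
\ref{comp}. For existence we may assume that $I$ is proper and, after a dilation,
that $\hbar=1$.

Let $\Pi$ be the orthogonal projection of $F$ onto $F_I^\perp$. Its range is
spanned by finitely many exponential polynomials. Hence
$W=\sum z_i\Pi\partial_i$ extends to a nonnegative operator of finite rank on
$F$. The Fock adjoint of $\rho$ is $\rho^*f=((1-\Pi)\partial_if)_i$. If
$f\in\dom\rho^*$, then $g\mapsto\langle\sum z_ig_i,f\rangle$ is bounded on
$I^{\oplus n}$, and by means of $\sigma$ also on $\Pol^{\oplus n}$. So
$\partial_if\in F$. Truncation of Taylor series now shows that $I$ is a core for
$\rho^*$.

\subsection{Reduction to a quiver}
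Let $V_m\ne0$ be the space of elements of $I$ of degree at most $m$, and let $p$
be the orthogonal projection onto it. Choose finitely many linear forms
$\alpha_j$ on $V_m$ and vectors $\beta_j\in V_m$ such that, for $f\in V_m$,
$$\sum_j|\alpha_jf|^2=\|(1-p)\gamma f\|^2,\qquad
\sum_j|\langle f,\beta_j\rangle|^2=\|(1-p)\rho^*f\|^2 .$$
The loops $pz_i$ and the arrows $\alpha_j:V_m\to\C$, $\beta_j:\C\to V_m$ form a
representation of a quiver with two vertices. Take $\eta=(n,-n\dim V_m)$. In a
subrepresentation $(V',0)$ the space $V'$ is invariant under $z_1$, so $V'=0$.
For a subrepresentation $(V',\C)$ with $V'\ne V_m$ the required inequality is
clear. So Theorem \ref{king} applies.

Scale the resulting inner products so that the one on $\C$ is standard. Write the
one on $V_m$ as $h_m=\langle H_m\cdot,\cdot\rangle$, and extend $H_m$ by the
identity on $V_m^\perp$. Now $\rho^\dagger=H_m^{-1}\rho^*H_m$, and King's
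equation at the first vertex says that
\begin{equation}\label{dir}
h_m(\gamma f)=h_m(\rho^\dagger f)+n\,h_m(f),\qquad f\in V_m .
\end{equation}

We claim that $H_m\ge1$. Otherwise let $\mu<1$ be its least eigenvalue, with
eigenspace $E\subset V_m$. For $f\in E$, equation \eqref{dir} gives
$$h_m(\gamma f)\le\mu\bigl(\|\rho^*f\|^2+n\|f\|^2\bigr)\le\mu\|\gamma f\|^2 .$$
Thus $z_1E\subset E$, which is impossible.

\subsection{An energy estimate}
For a self-adjoint operator $X$ on $F$ of finite rank with range in $\Pol$, put
$\mathsf e(X)^2=\sum_i\|[\partial_i,X]\|_{HS}^2$.

\begin{lemma}\label{sob}
We have $\|X\|\le C\,\mathsf e(X)$. A sequence with bounded $\mathsf e$ has a
subsequence converging strongly to a compact operator.
\end{lemma}

\begin{proof}
Write $X=\pi^{-n}\int\widehat X(\xi)\,T_\xi\,d\xi$, where
$T_\xi=\exp(\xi\cdot z-\bar\xi\cdot\partial)$ are the unitary Weyl operators.
Plancherel's formula and the relation $[\partial_i,T_\xi]=\xi_iT_\xi$ give
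$$\|X\|_{HS}^2=\pi^{-n}\int|\widehat X|^2,\qquad
\mathsf e(X)^2=\pi^{-n}\int|\xi|^2|\widehat X|^2 .$$
Split the integral for $X$ at $|\xi|=\delta$. By the Cauchy--Schwarz inequality,
and because $n\ge2$, the inner part has operator norm at most
$C\delta^{n-1}\mathsf e(X)$. The outer part has Hilbert--Schmidt norm at most
$\delta^{-1}\mathsf e(X)$. This proves the inequality, and shows that weak limits
are compact. For $f\in\Pol$ the vectors $z_iXf=Xz_if-[X,z_i]f$ are bounded in
terms of $\mathsf e(X)$. Since $\dom\gamma$ embeds compactly in $F$, weak
convergence is strong.
\end{proof}

Let $X=X_m=H_m-1\ge0$, extended by zero to $F$, and let $N=\sum z_i\partial_i$.
By \eqref{square} and \eqref{dir}, $\E_{h_m}(f,g)\ge0$ for $f\in V_m$ and all
$g\in\dom\rho$. Take $g=\rho^*f$, so that $\rho g=(N-W)f$. The Fock part of $h_m$
contributes $\langle Wf,f\rangle$. Using $X\Pi=0$ we get
$$p\Bigl(\sum_i(\partial_iXz_i+z_iX\partial_i)-NX-XN-nX+XW+WX+W\Bigr)p\ge0 .$$
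The terms without $W$ add up to $-\sum[z_i,[\partial_i,X]]$. Taking the trace
against $X$, we find
\begin{equation}\label{energy}
\mathsf e(X_m)^2\le2\Tr(X_mWX_m)+\Tr(X_mW).
\end{equation}

\subsection{Passage to the limit}
Suppose that $\|X_m\|\to\infty$ along a subsequence. By \eqref{energy} and Lemma
\ref{sob} we may assume that $X_m/\|X_m\|$ converges strongly to a compact
operator $Y\ge0$. The same two results give $1\le2C^2\Tr(YWY)$, so $Y\ne0$. The
form $a=\langle Y\cdot,\cdot\rangle$ is a supersolution on $I$, as the limit of
$h_m/\|X_m\|$.

Choose $b$ so large that $J=\J(\Psi_{V(I),b})\subset I$. Propositions \ref{quant}
and \ref{comp}, with $t=0$, show that $a$ vanishes on $J$. So its null space
$I_0\subset I$ has finite positive codimension. If all $g_i$ lie in $I_0$, then
$\E_a(f,sg)\ge0$ for all $s\in\C$ forces $a(f,\rho g)=0$. Hence $I_0$ is an
ideal. On the finite-dimensional Hilbert space $I/I_0$, the inequality $\E_a\ge0$
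says that $\sum[Z_i^\dagger,Z_i]\ge n$. This contradicts the vanishing of the
trace.

Therefore the $X_m$ are bounded. By \eqref{energy} and Lemma \ref{sob}, a
subsequence of $H_m$ converges strongly to an operator $H\ge1$ with $H-1$
compact. The inverses converge strongly too. The limit metric $h$ is a
supersolution. For $w\in I$ and large $m$, put $f_m=H_m^{-1}w$ in \eqref{dir}:
$$h_m(\gamma f_m)=\langle H_m^{-1}\rho^*w,\rho^*w\rangle+n\langle H_m^{-1}w,w\rangle .$$
The operator $\gamma$ is closed and norms are weakly lower semicontinuous. So
$f=H^{-1}w$ lies in $\dom\gamma$, and $h(\gamma f)\le h(\rho^\dagger f)+n\,h(f)$.
Such $f$ form a core for $\rho^\dagger=H^{-1}\rho^*H$. Hence $h$ is also a
subsolution, and Proposition \ref{exist} is proved.\qed

\section{The $J$-equation with prescribed singularities}\label{secJ}

Here we prove part (1) of Theorem \ref{main}. Fix $\Psi=\Psi_{S,b}$ with $b$ so
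large that
\begin{equation}\label{Psia}
\Psi\le2c\log|\ga|^2+O(1).
\end{equation}

\subsection{The envelope}
Define
\begin{equation}\label{env}
u=U_{\ga,c}=\sup\bigl\{v\in\Sub:\ v\le|z|^2,\ \ v\le c\log|\ga|^2+O(1)\bigr\}.
\end{equation}
The bound $O(1)$ is uniform in $v$. To see this, pass to a log resolution of
$\ga$. In a coordinate polydisc where $\ga$ is generated by a monomial $g$, the
function $v-c\log|g|^2$ is plurisubharmonic. It is bounded by its maximum on the
distinguished boundary, where $v\le|z|^2$ gives a uniform bound. So the
regularized supremum belongs to the family \eqref{env}, and equals $u$.

Since $u\ge\Psi$, we have $u\in\Sub_0$. Replacing $u$ by $\max(u,v)$ on an open
set $\Omega$ gives the following principle.
\begin{itemize}
\item[\bf(M)] Let $v\in\Sub(\Omega)$ satisfy $v\le c\log|\ga|^2+O(1)$, and let
$v\le u$ near $\partial\Omega$. If $\Omega$ is bounded, or if $v\le|z|^2$, then
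$v\le u$ on $\Omega$.
\end{itemize}
Apply it to $|z|^2+c\log|\ga|^2-C$ on a large ball. We get
$u=c\log|\ga|^2+O(1)$. In particular $\Psi-u\to-\infty$ at $S$.

\subsection{Continuity, and smoothness near infinity}
Fix $0<s<1$. For $a\in\C^n$ put
$$v_a(z)=(1-s)\bigl(u(z+a)+|z|^2-|z+a|^2\bigr)+s\Psi(z).$$
Then $v_a\in\Sub$ and $v_a\le|z|^2$. Consider the shells
$r/2\le\dist(z,S)\le r$ for small $r$. When $|a|$ is small in terms of $r$, we
have $v_a-u\le C+s(\Psi-u)$ there, with $C$ independent of $r$. For small $r$ the
right side is negative, and {\bf(M)} gives $v_a\le u$ on $\{\dist(z,S)>r/2\}$.
Evaluating at $x-a$, for $x\notin S$, we obtain
$$\liminf_{a\to0}u(x-a)\ge(1-s)u(x)+s\Psi(x).$$
Letting $s\to0$ shows that $u$ is continuous off $S$.

There $u$ is a viscosity solution of $\Lambda(u'')=1$. It is a subsolution since
$u\in\Sub$. If a smooth $\psi$ touched $u$ from below at $x$ with
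$\Lambda(\psi''(x))>1$, then $\psi+\varepsilon(r^2/2-|z-x|^2)$ would contradict
{\bf(M)} on the ball of radius $r$ about $x$, for small $\varepsilon$ and $r$.

We now use Savin's theorem \cite[Theorem 1.1]{Sa}. Let $\mathcal F$ be a
degenerate elliptic function of the real Hessian which is smooth and uniformly
elliptic near $0$, with $\mathcal F(0)=0$. Then continuous viscosity solutions of
$\mathcal F=0$ of sufficiently small sup norm on a unit ball are $C^{2,\alpha}$
on the half ball. This applies to $w=u-|z|^2$, which solves $\Lambda(1+w'')-1=0$
and tends to zero. Hence $u$ is $C^2$ outside a compact set.

\subsection{Second derivatives}
We adapt the method of holomorphic variations of Bedford and Taylor \cite{BT1}.
Our equation is not invariant under such variations. The next lemma shows that
strict convexity absorbs the error. Matrix norms are Hilbert--Schmidt norms.

\begin{lemma}\label{matrix}
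Let $A_\pm>0$ satisfy $\tr A_\pm^{-1}\le n$, let $|E|\le1/2$, and put
$X_\pm=(1\pm E)^*A_\pm(1\pm E)$. Then
$$\tr\Bigl(\frac{X_++X_-}2\Bigr)^{-1}\le n(1+4|E|^2).$$
\end{lemma}

\begin{proof}
Let $P_\pm=X_\pm^{-1}$, $\Sigma=P_++P_-$ and $D=P_+-P_-$. From
$A_\pm^{-1}=(1\pm E)P_\pm(1\pm E)^*$ we get $\Sigma\le8n$ and
$\tr P_\pm\pm2\re\tr(EP_\pm)\le n$. So $\frac12\tr\Sigma\le n+|E||D|$. Also
$$\Bigl(\frac{X_++X_-}2\Bigr)^{-1}=2P_+\Sigma^{-1}P_-
=\tfrac12\bigl(\Sigma-D\Sigma^{-1}D\bigr).$$
The trace is therefore at most $n+|E||D|-|D|^2/(16n)\le n+4n|E|^2$.
\end{proof}

Fix $q\in\ga$, and a large ball $B\supset S$ such that $u$ is $C^2$ near
$\partial B$. For small $a\in\C^n$ put
$$w_a(z)=\tfrac12\bigl(u(z+q(z)a)+u(z-q(z)a)\bigr).$$
The maps $z\mapsto z\pm q(z)a$ have Jacobian matrices $1\pm E$, with
$|E|\le C|a|$ on $B$. Apply Lemma \ref{matrix} to mollifications of $u$ and pass
to the limit. This gives $(1+C_1|a|^2)w_a\in\Sub(B)$. For $g\in\ga$, the
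difference $g(z\pm q(z)a)-g(z)$ is divisible by $q$ and so lies in $\ga$. Hence
$w_a\le c\log|\ga|^2+O(1)$. Near $\partial B$ we have $w_a\le u+C|a|^2$. Now
{\bf(M)} gives
$$(1+C_1|a|^2)w_a-C_2|a|^2\le u\quad\text{on }B .$$
Thus $u$ is locally semiconcave where $q\ne0$. Since $q$ and $B$ are arbitrary
and $u$ is subharmonic, $u$ is locally $C^{1,1}$ off $S$.

Locally off $S$ we now have $1/n\le u''\le C$ and $\Lambda(u'')=1$ almost
everywhere. The minimum defining $\Lambda(u'')$ can then be restricted to a
compact set of positive definite matrices. So $u$ is a strong solution, hence a
viscosity solution, of a concave uniformly elliptic equation. By the
Evans--Krylov theorem \cite[Theorem 6.6]{CC} it is $C^{2,\alpha}$. Since
\eqref{J} is an analytic elliptic equation, $u$ is real analytic.

\subsection{Uniqueness}
Let $\tilde u$ be another solution as in (1). It extends across $S$ to an element
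of $\Sub_0$, so $\tilde u\le u$. For $0<s<1$ the function
$w=(1-s)u+s\Psi-\tilde u$ tends to $-\infty$ at $S$ and to $0$ at infinity.
Definition \ref{defS}, with the minimizing matrix for $\tilde u''$ at each point,
gives $\tr((\tilde u'')^{-2}w'')\ge0$. By the maximum principle $w\le0$. Letting
$s\to0$ gives $u\le\tilde u$. This proves part (1).\qed

\section{The semiclassical limit}

Proposition \ref{deq} and \eqref{env} give, for every proper ideal and every
$\hbar$,
\begin{equation}\label{upper}
u_{I,\hbar}\le U_{I,\hbar}.
\end{equation}
Lower bounds will come from Corollary \ref{lower}.

\subsection{The case of powers of an ideal}
We finish the proof of Theorem \ref{main}. By \eqref{upper}, $u_k\le u$. With
$\Psi$ as in \eqref{Psia}, put
$$\varphi=\Bigl(1-\frac nk\Bigr)u+\frac nk\Psi\in\Sub_0 .$$
Then $\varphi/\hbar\le(k+n)\log|\ga|^2+O(1)$, so $\J(\varphi/\hbar)\subset\ga^k$
by {\bf(L3)}. Corollary \ref{lower} yields
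$$0\le u-u_k\le\frac{n(u-\Psi)+cC_n}{k}.$$
Since $u-\Psi$ is bounded outside any neighbourhood of $S$, this proves (2).

For (3), write $A=u''$, $A_k=u_k''$ and $d_k=|A_k^{-1/2}(A_k-A)A^{-1}|^2$.
Expanding $d_k$ and using $\tr A^{-1}=n$, we find
$$\tr\bigl(A^{-2}(u_k-u)''\bigr)=d_k+\bigl(n-\tr A_k^{-1}\bigr).$$
Both terms on the right are nonnegative, by \eqref{CR}. Multiply by a cutoff
function which is supported off $S$ and equals $1$ on $\Omega$, and integrate by
parts twice. By (2),
$$\int_\Omega d_k+\int_\Omega\bigl(n-\tr A_k^{-1}\bigr)\le C/k .$$
In the same way $\int_\Omega\tr A_k\le C$. On $\Omega$ we have
$|A_k-A|\le C(d_k\tr A_k)^{1/2}$, so the Cauchy--Schwarz inequality gives
$\int_\Omega|A_k-A|\le C/\sqrt k$. Finally, \eqref{CR} gives
$$|\Theta_k-A_k^{-1}|\le n-\tr A_k^{-1},\qquad|A_k^{-1}-A^{-1}|\le n^2|A_k-A|.$$
This proves (3).\qed

\subsection{Graded families}
We prove Theorem \ref{graded}. Put $U_m=U_{I_m,1/m}$. Since
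$I_m^l\subset I_{ml}$, we have $U_m\le U_{ml}$. So the solutions $U_{l!}$
increase to $u$ almost everywhere, and $U_1\le u\le|z|^2$. Mixed Monge--Amp\`ere
products are continuous along locally bounded increasing sequences \cite{BT2}.
Hence $u$ solves the equation off $V(I_1)$.

By \eqref{upper}, $u_{I_k,1/k}\le u$. Choose a barrier \eqref{Psi} with
$\Psi\le2\log|I_1|^2+O(1)$. Fix $m$ and $0<s<1$, and put
$\varphi=(1-s)U_m+s\Psi$. Since $I_1^m\subset I_m$,
$$\varphi\le\tfrac1m\log|I_m|^2+s\log|I_1|^2+O(1).$$
For $ks\ge nm+m+n$ it follows that
$$k\varphi\le(\lfloor k/m\rfloor+n)\log|I_m|^2+(m+n)\log|I_1|^2+O(1).$$
By {\bf(L3)}, $\J(k\varphi)\subset I_m^{\lfloor k/m\rfloor}I_1^m\subset I_k$.
Corollary \ref{lower} gives $u_{I_k,1/k}\ge\varphi-C_n/k$ for these $k$. Finally,
$\varphi\to u$ in $L^1_{\rm loc}$ as $s\to0$ and $m=l!\to\infty$.\qed

\subsection{Arbitrary sequences}
We prove Theorem \ref{all}. Necessity follows from Proposition \ref{deq}. The set
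of limits is closed, and by Theorem \ref{main} it contains every $U_{\ga,c}$ (the
lower bound in its proof also gives convergence in $L^1$ near $S$). So it
suffices to approximate a given $v\in\Sub$, $v\le|z|^2$, by such functions.

Say that $w$ has a \emph{pole of weight $t$} at $p$ if
$w\le t\log|z-p|^2+O(1)$ near $p$. Take for $\ga$ a product of powers of maximal
ideals. We see that the largest element of $\Sub$ below $|z|^2$ with finitely
many given poles of rational weights has the form $U_{\ga,c}$.

\subsubsection{A local model}
Let $Q$ be a Hermitian form with $\Lambda(Q'')>1$. Let $\theta_t$ be the supremum
of the functions $w\le0$ on $\C^n$ which have a pole of weight $t$ at $0$ and
satisfy $Q+w\in\Sub$. As in \eqref{env}, $\theta_t$ is itself such a function.
Let $\kappa\le0$ be $\log|z|^2$ times a cutoff function in the unit ball. For
large $r$ the function $t\kappa(z/r)$ belongs to the family. So $\theta_t$ has
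compact support, and $\theta_t=t\log|z|^2+O(1)$ near $0$. Also $\theta_t$
decreases in $t$, and $\theta_t(z)=t\theta_1(z/\sqrt t)$. The set
$D=\{\theta_1<0\}$ is a bounded open neighbourhood of $0$.

\begin{lemma}\label{null}
The boundary of $D$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Fix $t>1$. For small $r$ we have $B_r\subset\sqrt tD$, and
$\theta_t(z+a)\le\theta_1(z)$ whenever $r/2\le|z|\le r$ and $|a|\le r/4$. By
gluing, as in {\bf(M)}, this inequality holds for all $|z|\ge r/2$. Hence
$D+B_{r/4}\subset\sqrt tD$, and so $|\overline D|\le t^n|D|$. Let $t\to1$.
\end{proof}

\subsubsection{Placing the poles}
We first improve $v$. Replace it by $\max(v,G_b)$ with $b$ large, noting that
$G_b(z)=bG_1(z/\sqrt b)\to-\infty$ locally uniformly. Then mollify $v-|z|^2$.
Then take a convex combination, of small weight, with
$$\varphi_0=|z|^2-\varepsilon_0(1+|z|^2)^{-1/2}.$$
The Hessian of $-(1+|z|^2)^{-1/2}$ has trace at least $\frac14(1+|z|^2)^{-3/2}$
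and norm at most $C(1+|z|^2)^{-3/2}$. So $\Lambda(\varphi_0'')>1$ everywhere if
$\varepsilon_0$ is small. It is therefore enough to approximate a smooth
$\varphi\in\Sub_0$ with $\Lambda(\varphi'')>1$ everywhere.

Fix $\varepsilon>0$, and then a ball $B=B_R$ such that
$|z|^2-\varphi\le\varepsilon$ outside $B$. Let $\delta\in(0,1)$ be rational. For
$p\in B$ let $\theta^p_t$ and $D_p$ be the model for the form $Q_p$ with
$Q_p''=\varphi''(p)$. Choose a compact set $L_p\subset\sqrt{1-\delta}\,D_p$ with
$|L_p|\ge(1-\delta)^{n+1}|D_p|$. For all sufficiently small $t$, depending on
$p$, we claim the following.
\begin{enumerate}
\item[(a)] $p+\sqrt t\,\overline{D_p}\subset B$, and
$\int|\theta_t^p|\le\delta\,|\sqrt tD_p|$.
\item[(b)] $\varphi+(1-\delta)\theta_t^p(\cdot-p)\in\Sub$.
\item[(c)] If $w\in\Sub(B)$, $w\le\varphi$, and $w$ has a pole of weight
$(1-\delta)t$ at $p$, then $w<\varphi$ on $p+\sqrt tL_p$.
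\end{enumerate}
Claim (a) follows by scaling. The function in (b) is a convex combination of
$Q_p+\theta_t^p(\cdot-p)$ and $Q_p+(\varphi-Q_p)/\delta$. Both lie in $\Sub$ on a
fixed neighbourhood of $p$, which contains the support of $\theta_t^p(\cdot-p)$
for small $t$.

Suppose that (c) fails for functions $w_\nu$ at points $p+\sqrt{t_\nu}\,y_\nu$,
where $t_\nu\to0$ and $y_\nu\to y\in L_p$. The functions
$t_\nu^{-1}(w_\nu-\varphi)(p+\sqrt{t_\nu}\,z)$ are nonpositive, vanish at
$y_\nu$, and have complex Hessians bounded below. So a subsequence converges in
$L^1_{\rm loc}(\C^n)$ to some $w\le0$ with $Q_p+w\in\Sub$. By semicontinuity of
Lelong numbers, $w$ has a pole of weight $1-\delta$ at $0$. By Hartogs' lemma,
$w(y)=0$. This contradicts $w(y)\le\theta^p_{1-\delta}(y)<0$, and (c) follows.

For each $p$, the closed sets $p+\sqrt t\,\overline{D_p}$ with small rational $t$
shrink regularly to $p$. By Vitali's covering theorem, finitely many disjoint
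ones, with data $(p_j,t_j)$, cover a part of $B$ of measure at least
$(1-\delta)|B|$. By Lemma \ref{null}, the set
$L=\bigcup_j(p_j+\sqrt{t_j}L_{p_j})$ satisfies
\begin{equation}\label{Lbig}
|L|\ge(1-\delta)^{n+2}|B| .
\end{equation}
Let $U$ be the largest element of $\Sub$ below $|z|^2$ with poles of weights
$(1-\delta)t_j$ at the points $p_j$. By (b) and (a),
\begin{equation}\label{below}
U\ge\varphi+(1-\delta)\sum_j\theta_{t_j}^{p_j}(\cdot-p_j),\qquad
\int_{\C^n}(\varphi-U)_+\le\delta|B| .
\end{equation}

\subsubsection{The upper bound}
We show by Alexandrov's argument that $U\le\varphi+2\varepsilon$ when $\delta$ is
small. Outside $B$ we have $U\le\varphi+\varepsilon$. Suppose that
$U-\varphi>2\varepsilon$ somewhere. Then for every real linear form $\ell$ of
norm less than $\varepsilon/(2R)$, the function $U-\varphi-\ell$ attains its
maximum over $\overline B$ at an interior point $x$.

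Near such a point $U$ is smooth. The real Hessian of $U-\varphi$ at $x$ is
nonpositive and has trace at least $-\sup_B\Delta\varphi$. So its determinant is
bounded in terms of $\varphi$ and $R$. By the area formula for the gradient map,
the measure of the set of these points is bounded below by a positive constant
independent of $\delta$.

On the other hand, $U-\ell$ minus a constant touches $\varphi$ from below at $x$.
So $x\notin L$ by (c). For small $\delta$ this contradicts \eqref{Lbig}. Thus
$U\le\varphi+2\varepsilon$. Together with \eqref{below}, this shows that $U$ can
be made arbitrarily close to $\varphi$ in $L^1_{\rm loc}$.\qed

\section{Examples}

\subsection{The maximal ideal}
Let $\gm=(z_1,\dots,z_n)$, and let $N_k=\binom{k+n-1}n$ be the charge of
$\gm^k$. In degree $d\ge k$ the instanton is $\lambda_d$ times the Fock form,
where
$$\frac{\lambda_{d+1}}{\lambda_d}=1-N_k\Big/\binom{d+n}n,\qquad\lambda_d\to1 .$$
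These are solutions found in \cite{KS}. Their limit is the function
$U_{\gm,c}=G_c$ of \eqref{G}, and
$$G_c=|z|^2-\frac{c^n}{n-1}\,|z|^{2-2n}+\cdots,\qquad c^n=n!\lim\hbar^nN_k .$$
For $n=2$ we have $2y-t=\sqrt{t^2+4c^2}$, so $2G_c-|z|^2$ is the Eguchi--Hanson
potential. The unquantized charge found in \cite{STY} is thus, up to
normalization, a limit of integer charges multiplied by $\hbar^2$.

\subsection{Gravitational instantons of types $A$, $D$, $E$}
Let $\Gamma\subset SU(2)$ be a nontrivial finite group, and let $Y$ be the
minimal resolution of $\C^2/\Gamma$. Let $\omega_Y$ be a Ricci-flat ALE K\"ahler
form on $Y$ asymptotic to $\chi$ \cite{Kr}. Its pull-back to $\C^2\setminus0$ has
the same volume form as $\chi$, and has a potential $|z|^2+o(1)$ near infinity
\cite[Theorem 8.2.3]{Jo}.

\begin{corollary}
Suppose that $[\omega_Y]$ is a multiple of a rational class. Then there are an
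ideal $\ga$ and $c>0$ such that the forms $\ddb(2u_{\ga^k,c/k}-|z|^2)$ converge
in $L^1_{\rm loc}(\C^2\setminus0)$ to the pull-back of $\omega_Y$.
\end{corollary}

\begin{proof}
Write $[\omega_Y]=4\pi c\cdot c_1(\mathcal O(-E))$, where $E$ is an effective
exceptional divisor and $\mathcal O(-E)$ is globally generated. Its sections are
$\Gamma$-invariant polynomials, and they generate an ideal $\ga$ with
$V(\ga)=\{0\}$. Since $H^1(Y,\mathcal O)=0$, the pull-back of $\omega_Y$ is
$\ddb\Phi$ with $\Phi=2c\log|\ga|^2+O(1)$. A pluriharmonic function outside a
ball extends to $\C^2$, so we can arrange that $\Phi-|z|^2\to0$ at infinity. As
$\det\Phi''=1$, the function $(\Phi+|z|^2)/2$ solves \eqref{J}. By uniqueness it
is $U_{\ga,c}$, and Theorem \ref{main} applies.
\end{proof}

For these metrics this answers the question of \cite{STY}, in the limit of large
charge.

\begin{remark}
For a general ideal, the Ricci-flat metric of Theorem \ref{main} lives on
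$\C^2\setminus S$, and we make no claim that it has a smooth completion. Already
for $\ga=\gm$ it is a double cover of the Eguchi--Hanson metric, branched along
the exceptional curve.
\end{remark}

\end{document}
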